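# Global Stability of the Lamb–Oseen Vortex in a Viscous Axisymmetric Fluid with Swirl

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of axisymmetric solutions with swirl of the three-dimensional Navier–Stokes equations which carry circulation at infinity. If the initial velocity differs from a columnar flow by a field of finite energy, every axisymmetric Leray solution becomes smooth and converges to the Lamb–Oseen vortex with the same circulation. Neither the circulation nor the perturbation is assumed small. We also show that the vortex is stable to axisymmetric perturbations uniformly in the Reynolds number. Finally, it is the only axisymmetric flow issued from a straight vortex filament, both in the energy class and in a scale-invariant class. The proofs rest on a Lyapunov functional, the sum of the kinetic energy of the perturbation and a relative entropy of the angular momentum.

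## 1 Introduction

Consider the Navier–Stokes equations in $\mathbb R^3$ with unit viscosity and no external force,
$$
\partial_tu+u\cdot\nabla u=\Delta u-\nabla P,\qquad \operatorname{div}u=0. \tag{1.1}
$$
The velocity $u=u_re_r+u_\theta e_\theta+u_ze_z$ is *axisymmetric* if its components in the cylindrical coordinates $(r,\theta,z)$ do not depend on $\theta$. The component $u_\theta$ is the *swirl*. For such flows the angular momentum $\Gamma=ru_\theta$ solves
$$
\partial_t\Gamma+u\cdot\nabla\Gamma=L\Gamma,\qquad L=\Delta-\frac2r\partial_r. \tag{1.2}
$$

Without swirl, the long-time behaviour is well understood. Solutions are global by the work of Ladyzhenskaya [14] and of Ukhovskii and Yudovich [18]. Gallay and Šverák [6] proved that they tend to zero in scale-invariant norms. Vila [19] computed the first two terms of their expansion and asked how far the analysis extends to flows with swirl. When the energy is finite, the energy inequality makes any solution small after some time, and the asymptotics can then be found by perturbing the heat equation [9].

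The swirl also allows a regime which never becomes small. If $\Gamma$ has a nonzero limit $\alpha$ as $r\to+\infty$, the expected asymptotic state is the *Lamb–Oseen vortex* $\alpha u^G$, where
$$
u^G(t,x)=\frac{1-e^{-y}}{r}\,e_\theta,\qquad y=\frac{r^2}{4t}. \tag{1.3}
$$
This self-similar solution has circulation $2\pi\alpha$, so its Reynolds number is constant in time. In two dimensions, Giga and Kambe [11] proved convergence to it for small data, and Gallay and Wayne [10] for all integrable vorticities. The proof in [10] uses the maximum principle for the vorticity, which fails in three dimensions.

In $\mathbb R^3$, Bedrossian, Germain and Harrop-Griffiths [1] proved stability for every $\alpha$ under *small* perturbations, with no symmetry assumption. For a large perturbation $w$, the energy method gives $\|w(t)\|_{L^2}=O(t^{C|\alpha|})$. By scaling, this bound is useful only if $C|\alpha|<\frac14$. To our knowledge, no convergence result in $\mathbb R^3$ was known when the circulation and the perturbation are both large. The present paper proves one in the axisymmetric class.

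We call *columnar flow of circulation $2\pi\alpha$* a field $\bar u(t)=e^{t\Delta}\bar u_0$, where $\bar u_0=\bar u_{0,\theta}(r)e_\theta+\bar u_{0,z}(r)e_z$ is Lipschitz on $\mathbb R^3$ and
$$
r\,\bar u_{0,\theta}(r)\to\alpha,\qquad r\,\bar u_{0,z}(r)\to0\qquad\text{as }r\to+\infty. \tag{1.4}
$$
Since $\bar u\cdot\nabla\bar u=-\bar u_\theta^2e_r/r$ is a gradient, $\bar u$ solves (1.1). Throughout, $\bar u$ is either a columnar flow or, for $t>0$, the vortex $\alpha u^G(t)=e^{t\Delta}(\alpha e_\theta/r)$. The perturbation $w=u-\bar u$ satisfies
$$
\partial_tw+\bar u\cdot\nabla w+w\cdot\nabla\bar u+w\cdot\nabla w=\Delta w-\nabla q,\qquad\operatorname{div}w=0. \tag{1.5}
$$

An *axisymmetric Leray solution* on an interval $I$ is an axisymmetric distributional solution $w\in C_w(I,L^2)\cap L^2_{\rm loc}(I,H^1)$ of (1.5) such that
$$
\frac12\|w(t)\|_2^2+\int_s^t\|\nabla w\|_2^2\leqslant\frac12\|w(s)\|_2^2-\int_s^t\!\!\int w_r\Big(w_\theta\,r\partial_r\frac{\bar u_\theta}{r}+w_z\,\partial_r\bar u_z\Big) \tag{1.6}
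$$
for almost every $s\in I$ and all later $t\in I$. Such times $s$ are called *admissible*. Leray's construction [15] applies to (1.5) and preserves the symmetry. It yields a global solution from any axisymmetric divergence-free datum in $L^2$, with the initial time admissible.

**Theorem 1.1.** *Take $\alpha\in\mathbb R$, a columnar flow $\bar u$ of circulation $2\pi\alpha$, and any axisymmetric Leray solution $w$ on $[0,+\infty[$. Then $u=\bar u+w$ is smooth for large times, and*
$$
\|u(t)-\bar u(t)\|_{L^p(\mathbb R^3)}=\underset{t\to+\infty}{o}\big(t^{\frac3{2p}-\frac34}\big) \tag{1.7}
$$
*for every $p\in[2,+\infty]$. In particular, uniformly on $\mathbb R^3$,*
$$
u(t,x)=\frac\alpha r\Big(1-e^{-\frac{r^2}{4t}}\Big)e_\theta+\underset{t\to+\infty}{o}\big(t^{-\frac12}\big). \tag{1.8}
$$

**Theorem 1.2.** *Take $\bar u=\alpha u^G$ and an axisymmetric Leray solution $w$. For every admissible $s>0$ and every $t>s$,*
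$$
\|w(t)\|_2^2+2\int_s^t\|\nabla w\|_2^2\leqslant\|w(s)\|_2^2+\frac{2|\alpha|}{s}\,\|r\,w_\theta(s)\|_{L^1(\mathbb R^3)}. \tag{1.9}
$$

**Remarks.**

1. Theorem 1.1 contains no smallness, sign or moment condition. The columnar flow may carry an axial jet and may be centrifugally unstable at first. The solution is not assumed to stay smooth at intermediate times.
2. Written for $w/\alpha$, inequality (1.9) no longer contains $\alpha$. It is therefore a stability estimate uniform in the Reynolds number. If $w_\theta(s)=0$, the energy of the perturbation never exceeds its value at time $s$. This covers a swirl-free vortex ring of any strength placed around the vortex.
3. For an ideal fluid, the functional we use is the energy–Casimir functional behind the nonlinear form of Rayleigh's criterion; see Szeri and Holmes [17]. Gallay and Šverák [8] applied a functional of Arnold's type to the local stability of the planar viscous vortex. The new point here is that the axisymmetric functional of the Lamb–Oseen vortex is dissipated by viscosity at every amplitude. The reason is that it is built from power entropies with exponents in $[1,2]$, the range in which relative entropies are known to be jointly convex (see [4]).

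The same functional applies as $t\to0$, when $\alpha u^G(t)$ tends to the velocity $\alpha e_\theta/r$ of a straight vortex filament. Among two-dimensional flows, the solution with this datum is unique [10, 5]. Gallay and Šverák [7, comment 6 after Theorem 1.1] raised the question of uniqueness among three-dimensional flows. It is known for solutions close to the vortex in self-similar variables [1], and for solutions which attain the filament in a sufficiently strong sense [2]. Axisymmetry alone does not ensure uniqueness for large critical data [3].

**Theorem 1.3.** *Take $\alpha\in\mathbb R$ and an axisymmetric solution $u$ of (1.1) on $]0,T]$. Suppose that one of the following holds.*

*(i) The difference $w=u-\alpha u^G$ is an axisymmetric Leray solution on $]0,T]$, and $\|w(t)\|_2\to0$ as $t\to0$.*

*(ii) The solution is smooth, $|u(t,x)|\leqslant K(r+\sqrt t)^{-1}$ for some $K>0$, and $u(t)\to\alpha e_\theta/r$ in the sense of distributions as $t\to0$.*

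*Then $u=\alpha u^G$.*

In (ii), the constant $K$ is arbitrary and no decay or periodicity along the axis is required.

Section 2 introduces the relative entropy and computes its evolution. Section 3 derives the main a priori bound and proves theorems 1.1 and 1.2. Section 4 proves theorem 1.3. The last section applies the method to the flow between rotating cylinders.

### Notations

Integrals without a domain are taken over $\mathbb R^3$ with the Lebesgue measure, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb R^3)$. We write $x=(x',z)$ with $x'\in\mathbb R^2$, and $\Omega$ for the half-plane $\{(r,z)\mid r>0\}$.

The variable $y$ is the one defined in (1.3). The Leray projector is $\mathbb P$, and $C$ denotes a generic positive constant. We shall use the operators
$$
\mathcal A=\partial_t+\Delta+\frac2r\partial_r,\qquad \mathcal Bh=(yh)''-(yh)'=yh''+(2-y)h'-h,
$$
which are related by $\mathcal A\big(t^{-1}h(y)\big)=t^{-2}(\mathcal Bh)(y)$. On $\{r>0\}$, the formal adjoint of $\partial_t-L$ is $-\mathcal A$.

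## 2 The Relative entropy associated with a columnar flow

### 2.1 Columnar flows at large times

**Lemma 2.1.** *Set $U_t(x)=\sqrt t\,\bar u(t,\sqrt t\,x)$. For every multi-index $\beta$, the field $(1+r)\partial^\beta U_t$ is bounded uniformly in $t>0$. It converges uniformly to $\alpha(1+r)\partial^\beta u^G(1)$ as $t\to+\infty$.*

*Proof.* The field $U_t$ is the two-dimensional heat evolution, at time $1$, of $\sqrt t\,\bar u_0(\sqrt t\,\cdot)$. This datum is bounded by $C/r$. The convolution in $\mathbb R^2$ of $1/r$ with the modulus of a derivative of the Gaussian is at most $C_\beta/(1+r)$. This gives the bound.

Given $\eta>0$, (1.4) provides $R$ such that $|\bar u_0-\alpha e_\theta/r|\leqslant(\eta+C\mathbf 1_{r\leqslant R})/r$. Hence, for $t\geqslant R^2$,
$$
(1+r)\,\big|\partial^\beta\big(U_t-\alpha u^G(1)\big)\big|\leqslant C_\beta\big(\eta+Rt^{-1/2}\big).\qquad\square
$$

In particular, the angular momentum $x_1U_{t,2}-x_2U_{t,1}$ converges to $\alpha(1-e^{-r^2/4})$ uniformly with all its derivatives. We also have
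$$
\Big|r\partial_r\frac{\bar u_\theta}r\Big|+|\partial_r\bar u_z|\leqslant\frac{K_0}{r\sqrt t}\quad(t>0),\qquad\lim_{t\to+\infty}t\,\|\nabla(\bar u-\alpha u^G)(t)\|_\infty=0. \tag{2.1}
$$

### 2.2 The Entropy density

For $\rho\geqslant0$ and $\delta\geqslant0$, define
$$
f(\rho)=\int_0^1\rho^a\,da=\frac{\rho-1}{\ln\rho},\qquad g_\delta(y)=f(e^{-y}+\delta).
$$
The function $f$ is continuous and increasing, with $f(0)=0$ and $3<f(8)<4$. It expresses the angular velocity of the vortex in terms of its angular momentum $1-e^{-y}$:
$$
\frac{u^G_\theta}{r}=\frac{f(e^{-y})}{4t}=\frac{g_0(y)}{4t}. \tag{2.2}
$$

**Lemma 2.2.** *For all $\sigma,\bar\sigma>0$ and all vectors $X,Y$,*
$$
f'(\sigma)|X|^2-2f'(\bar\sigma)\,X\cdot Y+\big(f'(\bar\sigma)-f''(\bar\sigma)(\sigma-\bar\sigma)\big)|Y|^2\geqslant0.
$$

*Proof.* The expression is linear in $f$, so it suffices to treat $f(\rho)=\rho^a$ with $0<a<1$. After division by $a$, the matrix of the form is
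$$
\begin{pmatrix}\sigma^{a-1}&-\bar\sigma^{a-1}\\-\bar\sigma^{a-1}&\bar\sigma^{a-2}\big(a\bar\sigma+(1-a)\sigma\big)\end{pmatrix}.
$$
Its diagonal entries are positive. Its determinant is nonnegative because $a\bar\sigma+(1-a)\sigma\geqslant\bar\sigma^a\sigma^{1-a}$. $\square$

Given $\mu\in[0,1[$, write $\tilde\sigma=\min(\max(\sigma,\mu),8)$ and $\sigma^\sharp=\sigma-\tilde\sigma$. For $\sigma\in\mathbb R$ and $\bar\sigma\in\,]\mu,8[$, set
$$
c(\sigma,\bar\sigma)=\int_{\bar\sigma}^{\sigma}\big(f(\tilde\lambda)-f(\bar\sigma)\big)\,d\lambda. \tag{2.3}
$$
Then
$$
0\leqslant c(\sigma,\bar\sigma)\leqslant4|\sigma-\bar\sigma|,\qquad c(\sigma,\bar\sigma)\leqslant C_\mu(\sigma-\bar\sigma)^2\ \text{ if }\mu>0, \tag{2.4}
$$
and $c$ is the sum of three nonnegative terms:
$$
c(\sigma,\bar\sigma)=c(\tilde\sigma,\bar\sigma)+(\mu-\sigma)_+\big(f(\bar\sigma)-f(\mu)\big)+(\sigma-8)_+\big(f(8)-f(\bar\sigma)\big). \tag{2.5}
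$$

### 2.3 Evolution along a Leray solution

Suppose that $\alpha\neq0$, and let $w$ be an axisymmetric Leray solution. Put $u=\bar u+w$ and
$$
\sigma=1+\delta-\frac{ru_\theta}\alpha,\qquad\bar\sigma=1+\delta-\frac{r\bar u_\theta}\alpha,\qquad g=f(\bar\sigma),\qquad c=c(\sigma,\bar\sigma). \tag{2.6}
$$
Thus $\sigma-\bar\sigma=-rw_\theta/\alpha$. When $\bar u=\alpha u^G$, we have $g=g_\delta(y)$.

The Lyapunov functional of the vortex is $\frac12\|w\|_2^2+\frac{\alpha^2}{4t}\int c$, with $\delta=\mu=0$. It may be infinite for $w\in L^2$. Positive values of $\delta$ and $\mu$, together with a weight, will make it equivalent to the energy at the price of a small error.

**Proposition 2.3.** *Let $J$ be a compact interval of positive times on which $w$ is defined. Suppose that $\mu>0$ and $2\mu\leqslant\bar\sigma\leqslant2$ on $J\times\mathbb R^3$. Let $W=W(t,r)\geqslant0$ be smooth on $J\times\mathbb R^3$, with*
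$$
W+|\partial_tW|+|\nabla W|+|\nabla^2W|\leqslant C(1+r^2)^{-1}.
$$
*Set $W_-=W(g-f(\mu))$ and $W_+=W(f(8)-g)$. Then for all $s<t$ in $J$,*
$$
\begin{aligned}
\Big[\int Wc\Big]_s^t\leqslant{}&\int_s^t\!\!\int w_r\Big(c\,\partial_rW+\frac{rw_\theta}{\alpha}\,W\partial_rg\Big)\\
&+\int_s^t\!\!\int\Big(c(\tilde\sigma,\bar\sigma)\,\mathcal AW+(\mu-\sigma)_+\,\mathcal AW_-+(\sigma-8)_+\,\mathcal AW_+\Big).
\end{aligned} \tag{2.7}
$$

*Proof.* Testing the equation with the divergence-free fields $\varphi(t,r,z)e_\theta$ shows that $\sigma$ solves (1.2) in the sense of distributions on $\{r>0\}$. The smooth function $\bar\sigma$ satisfies $\partial_t\bar\sigma=L\bar\sigma$ and $u\cdot\nabla\bar\sigma=w_r\partial_r\bar\sigma$.

On compact subsets of the two-dimensional domain $\Omega$, both $u$ and $\sigma$ belong to $L^\infty_tL^2\cap L^2_tH^1\subset L^4_tL^4$. Hence $\partial_t\sigma\in L^2_tH^{-1}_{\rm loc}(\Omega)$, and $\sigma$ is continuous in time with values in $L^2_{\rm loc}(\Omega)$. We may therefore multiply the equation by the Lipschitz function $f(\tilde\sigma)$ of $\sigma$ and use the chain rule. Since $\partial_{\bar\sigma}c=-f'(\bar\sigma)(\sigma-\bar\sigma)$, this gives on $\{r>0\}$
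$$
(\partial_t+u\cdot\nabla-L)\,c=-(\sigma-\bar\sigma)\,w_r\,\partial_rg-Q, \tag{2.8}
$$
where
$$
Q=f'(\tilde\sigma)|\nabla\tilde\sigma|^2-2f'(\bar\sigma)\nabla\sigma\cdot\nabla\bar\sigma+\big(f'(\bar\sigma)-f''(\bar\sigma)(\sigma-\bar\sigma)\big)|\nabla\bar\sigma|^2.
$$

Insert $\sigma=\tilde\sigma+\sigma^\sharp$ and apply lemma 2.2 at $(\tilde\sigma,\bar\sigma)$. Using $f''(\bar\sigma)|\nabla\bar\sigma|^2=(L-\partial_t)g$ and $2\Delta-L+\partial_t=\mathcal A$, we get
$$
-Q\leqslant2\nabla\sigma^\sharp\cdot\nabla g+\sigma^\sharp(L-\partial_t)g=2\operatorname{div}(\sigma^\sharp\nabla g)-\sigma^\sharp\mathcal Ag. \tag{2.9}
$$

We test (2.8) and (2.9) with $W\zeta_\eta$. Here $\zeta_\eta$ is an axisymmetric cut-off equal to $1$ on $\{r\geqslant2\eta,\ |x|\leqslant1/\eta\}$ and supported in $\{r\geqslant\eta,\ |x|\leqslant2/\eta\}$. It can be chosen so that $|\nabla\zeta_\eta|^2+|\mathcal A\zeta_\eta|\leqslant C(1+r^{-2})$. The terms containing derivatives of the cut-off are
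$$
Wc\,(\mathcal A\zeta_\eta+u\cdot\nabla\zeta_\eta)+2c\,\nabla W\cdot\nabla\zeta_\eta-2W\sigma^\sharp\,\nabla g\cdot\nabla\zeta_\eta.
$$
Since $\sigma^\sharp\neq0$ implies $|\sigma-\bar\sigma|\geqslant\mu$, estimate (2.4) gives
$$
c+|\sigma^\sharp|\leqslant C\min(r|w|,\,r^2|w|^2).
$$
Moreover $\bar u$, $\nabla g$ and $\mathcal Ag$ are bounded on $J\times\mathbb R^3$ by lemma 2.1. The cut-off terms are thus bounded by $C|w|^2$ and tend to zero pointwise. All the other integrands are also bounded by $C|w|^2$. Dominated convergence as $\eta\to0$ yields
$$
\Big[\int Wc\Big]_s^t\leqslant\int_s^t\!\!\int\Big(w_r\big(c\,\partial_rW-(\sigma-\bar\sigma)W\partial_rg\big)+c\,\mathcal AW-\sigma^\sharp\big(2\nabla W\cdot\nabla g+W\mathcal Ag\big)\Big).
$$
This is (2.7), by (2.5) and the identity $\mathcal A(Wg)=g\,\mathcal AW+2\nabla W\cdot\nabla g+W\mathcal Ag$. $\square$

### 2.4 Choice of the weight

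**Lemma 2.4.** *For every $\eta\in\,]0,1]$ there exist $\delta\in\,]0,\frac12[$ and a smooth function $\phi:[0,+\infty[\to\,]0,1]$ with the following properties.*

*(i) The function $y\phi$ is bounded, and $(1+y)|\phi'|+(1+y)^2|\phi''|\leqslant3\phi$.*

*(ii) We have $y|\phi'|+y|\phi g_\delta'-g_0'|\leqslant\eta$ and $y|g_\delta'|\leqslant2$.*

*(iii) We have $\mathcal B(\phi h)\leqslant\eta\,\phi h$ for each of the functions $h=1$, $h=g_\delta$ and $h=f(8)-g_\delta$.*

*Proof.* We first choose $\delta$. Differentiating $\xi g_0(\xi)=1-e^{-\xi}$ twice shows that, for $\xi>0$,
$$
0<g_0\leqslant\min(1,1/\xi),\qquad0<-g_0'\leqslant g_0/\xi,\qquad0<g_0''\leqslant2g_0/\xi^2.
$$
Put $\vartheta=e^{-y}/(e^{-y}+\delta)$ and $\xi=-\ln(e^{-y}+\delta)=y+\ln\vartheta$. Then $g_\delta(y)=g_0(\xi)$, $\xi'=\vartheta$ and $\xi''=-\vartheta(1-\vartheta)$. It follows that
$$
\mathcal Bg_\delta=y\vartheta^2g_0''(\xi)-y\vartheta(2-\vartheta)g_0'(\xi)+2\vartheta g_0'(\xi)-g_0(\xi).
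$$

Take $Y\geqslant2$, $0\leqslant\delta\leqslant e^{-Y}$ and $y\geqslant Y$, so that $\xi\geqslant Y/2\geqslant1$. Since $y\vartheta=\xi\vartheta+\vartheta|\ln\vartheta|\leqslant\xi\vartheta+1$, we have $y\vartheta\leqslant\xi+1$ and $y\vartheta(2-\vartheta)\leqslant\xi+2$. Therefore
$$
y|g_\delta'|\leqslant\frac4Y,\qquad-3\leqslant\mathcal Bg_\delta\leqslant\Big(\frac{2(\xi+1)}{\xi^2}+\frac2\xi\Big)g_\delta\leqslant\frac{12}Y\,g_\delta.
$$
On $[0,Y]$, the function $g_\delta$ tends to $g_0$ in $C^2$ as $\delta\to0$, and $\mathcal Bg_0=-2e^{-y}$. Recall also that $\mathcal B1=-1$ and $f(8)>3$. Taking $Y$ large and then $\delta>0$ small, we obtain on $[0,+\infty[$
$$
y|g_\delta'-g_0'|\leqslant\frac\eta3,\qquad\mathcal Bh\leqslant\frac\eta2\,h\quad\text{for the three functions }h. \tag{2.10}
$$
In particular $y|g_\delta'|\leqslant2$.

Now $\delta$ is fixed. Each $h$ has a positive lower bound, and its derivatives decay exponentially. There is thus $Y'$ such that
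$$
2|h'|+|yh''+(2-y)h'|\leqslant\eta h\quad\text{and}\quad y|g_\delta'|\leqslant\frac\eta3\qquad\text{for }y\geqslant Y'. \tag{2.11}
$$
For $\Lambda\geqslant e$, set
$$
\phi(y)=\frac1{\ln\Lambda}\int_\Lambda^{\Lambda^2}\frac{d\lambda}{\lambda+y}.
$$
This function satisfies $\phi(0)=1$ and
$$
y\phi\leqslant\Lambda^2,\qquad|\phi'|\leqslant\frac\phi{\Lambda+y},\qquad|\phi''|\leqslant\frac{2\phi}{(\Lambda+y)^2},\qquad y|\phi'|\leqslant\frac1{\ln\Lambda}.
$$
This proves (i). Moreover $y\phi$ is increasing and concave, so $\mathcal B\phi\leqslant0$. By (2.11) and the identity
$$
\mathcal B(\phi h)=h\,\mathcal B\phi+2y\phi'h'+\phi\big(yh''+(2-y)h'\big),
$$
property (iii) holds on $[Y',+\infty[$ for every $\Lambda$. Finally $\phi\to1$ in $C^2([0,Y'])$ as $\Lambda\to+\infty$. By (2.10) and (2.11), properties (ii) and (iii) hold everywhere when $\Lambda$ is large. $\square$

## 3 Time-asymptotic behaviour of the velocity

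### 3.1 The A priori bound

The next statement is the main step of the paper. It replaces the exponent $C|\alpha|$ of the energy method by an arbitrarily small one. With the notations (2.6), define
$$
H(t)=\frac12\|w(t)\|_2^2+\frac{\alpha^2}{4t}\int\phi(y)\,c. \tag{3.1}
$$
If $\alpha=0$, the second term is omitted.

**Proposition 3.1.** *For every $\varepsilon>0$, one can choose $\delta,\mu>0$, a weight $\phi$ and constants $T_\varepsilon,C_\varepsilon$, depending only on $\varepsilon$ and $\bar u$, with the following property. For every axisymmetric Leray solution, every admissible $s>T_\varepsilon$ and every $t\geqslant s$,*
$$
\frac12\|w(t)\|_2^2\leqslant H(t)\leqslant C_\varepsilon\|w(t)\|_2^2,\qquad H(t)+\int_s^t\|\nabla w\|_2^2\leqslant\Big(\frac ts\Big)^{\varepsilon}H(s). \tag{3.2}
$$
*If $\bar u=\alpha u^G$, one can take $T_\varepsilon=0$.*

*Proof.* If $\alpha=0$, the claim follows from (1.6) and (2.1). Suppose that $\alpha\neq0$. Take $\delta$ and $\phi$ from lemma 2.4, with $\eta$ to be fixed at the end, and set $W=\phi(y)/(4t)$. Property (i) gives
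$$
\sqrt t\,|\partial_rW|+t|\mathcal AW|\leqslant CW,\qquad(t+r^2)W\leqslant C_\eta. \tag{3.3}
$$
Together with (2.4), this proves the first part of (3.2) for any $\mu>0$.

Write $g=g_\delta(y)+\gamma$. By lemma 2.1, $\delta/2\leqslant\bar\sigma\leqslant2$ for large $t$, and $f$ is smooth on this range. The same lemma and the equation $\partial_t\bar\sigma=L\bar\sigma$ show that
$$
n(t):=\|\gamma\|_\infty+\sqrt t\,\|\partial_r\gamma\|_\infty+t\|\mathcal A\gamma\|_\infty+t\|\nabla(\bar u-\alpha u^G)\|_\infty\xrightarrow[t\to+\infty]{}0.
$$
Here we used that $r^{-1}\partial_r$ of a smooth radial function is bounded by its Hessian. If $\bar u=\alpha u^G$, then $n\equiv0$.

Consider first the second line of (2.7). Property (iii) and (3.3) give $t\mathcal AW\leqslant\eta W$ and
$$
t\mathcal AW_-\leqslant\big(\eta g_\delta+Cf(\mu)+Cn\big)W,\qquad t\mathcal AW_+\leqslant\big(\eta(f(8)-g_\delta)+Cn\big)W.
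$$
The functions $g_\delta$ and $f(8)-g_\delta$ have positive lower bounds. If $\mu\leqslant\delta/4$ and $n(t)$ are small enough, we thus have $t\mathcal AW_\pm\leqslant2\eta W_\pm$. By (2.5), the integrand in the second line of (2.7) is then at most $2\eta\,Wc/t$.

Now multiply (2.7) by $\alpha^2$ and add it to (1.6). Besides the term just estimated, the integrand on the right-hand side is
$$
w_rw_\theta\Big(\alpha W\,r\partial_rg-r\partial_r\frac{\bar u_\theta}r\Big)-w_rw_z\,\partial_r\bar u_z+\alpha^2w_r\,c\,\partial_rW. \tag{3.4}
$$
By (2.2), the leading parts of the two terms in the bracket cancel:
$$
\Big|\alpha W\,r\partial_rg-r\partial_r\frac{\bar u_\theta}r\Big|\leqslant\frac{|\alpha|}{2t}\,y|\phi g_\delta'-g_0'|+\frac{C_{\eta,\alpha}\,n}{t}.
$$
Also $|\partial_r\bar u_z|\leqslant n/t$, and (2.4) gives $\alpha^2c\,|\partial_rW|\leqslant2|\alpha|\,|w_\theta|\,y|\phi'|/t$. By property (ii), the quantity (3.4) is at most $(3|\alpha|\eta+C_{\eta,\alpha}n)|w|^2/t$.

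Choosing first $\eta$ small, then $\mu$ small and $T_\varepsilon$ large, we obtain
$$
H(t)+\int_s^t\|\nabla w\|_2^2\leqslant H(s)+\varepsilon\int_s^tH(\tau)\,\frac{d\tau}\tau.
$$
Grönwall's lemma concludes the proof. When $n\equiv0$, no restriction on $s>0$ has been used. $\square$

*Proof of theorem 1.2.* Since $\phi\leqslant1$, the first bound in (2.4) gives
$$
2H(s)\leqslant\|w(s)\|_2^2+\frac{2|\alpha|}s\|rw_\theta(s)\|_1,
$$
whatever the parameters are. Insert this in (3.2) and let $\varepsilon\to0$. $\square$

### 3.2 Regularity at large times

In the rest of this section, $w$ is as in theorem 1.1. Proposition 3.1 with $\varepsilon=\frac18$ gives
$$
\|w(t)\|_2^2\leqslant Ct^{1/8}\qquad\text{for }t\geqslant1. \tag{3.5}
$$

**Lemma 3.2.** *There exists $T_1\geqslant4$ such that, for $t\geqslant T_1$, the solution $w$ is smooth and*
$$
t^{3/4}\|w(t)\|_\infty+t^{1/2}\|\nabla w(t)\|_2\leqslant C\sup_{t/4\leqslant\tau\leqslant t}\|w(\tau)\|_2. \tag{3.6}
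$$

*Proof.* This is Leray's argument [15]. The field $w^\lambda(t,x)=\lambda w(\lambda^2t,\lambda x)$ is a Leray solution of (1.5) around the rescaled flow $\bar u^\lambda$. By lemma 2.1, $\bar u^\lambda$ and its derivatives are bounded on $[1,4]\times\mathbb R^3$ uniformly in $\lambda$. By (3.5),
$$
m_\lambda^2:=\sup_{[1,4]}\|w^\lambda\|_2^2=\lambda^{-1}\sup_{[\lambda^2,4\lambda^2]}\|w\|_2^2\leqslant C\lambda^{-3/4}.
$$
The energy inequality from an admissible time in $[1,\frac32]$ bounds $\int_{3/2}^4\|\nabla w^\lambda\|_2^2$ by $Cm_\lambda^2$. There is thus an admissible $s\in[\frac32,2]$ with $\|w^\lambda(s)\|_{H^1}\leqslant Cm_\lambda$.

For large $\lambda$, the classical theory of small $H^1$ data applies on $[s,4]$, since the terms containing $\bar u^\lambda$ only contribute a bounded Grönwall factor. It provides a strong solution starting from $w^\lambda(s)$, smooth on $]s,4]$, whose $H^2$ norm is at most $Cm_\lambda$ on $[3,4]$. By weak–strong uniqueness, this solution is $w^\lambda$. Scaling back with $t=4\lambda^2$ gives (3.6). $\square$

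### 3.3 The Linearised equation

Let $S(t,s)$ be the evolution operator of
$$
\partial_tv+\mathbb P(\bar u\cdot\nabla v+v\cdot\nabla\bar u)=\Delta v
$$
on axisymmetric divergence-free fields in $L^2$.

**Lemma 3.3.** *The operators $S(t,s)$ are bounded on $L^2$ uniformly for $t\geqslant s>0$. For fixed $s$ and $v_0$, $\|S(t,s)v_0\|_2\to0$ as $t\to+\infty$.*

*Proof.* The coefficients do not depend on $z$. As in [1], we take the Fourier transform in this variable. Write $\hat v(t,x',k)$ for the result and $N(t,k)$ for its norm in $L^2(\mathbb R^2)$.

The planar field $\hat v_re_r$ is curl-free and has divergence $-ik\hat v_z$. Hence
$$
\|\hat v_r/r\|_{L^2(\mathbb R^2)}\leqslant\|\nabla_{x'}(\hat v_re_r)\|_{L^2(\mathbb R^2)}=|k|\,\|\hat v_z\|_{L^2(\mathbb R^2)}.
$$
As in (1.6), both production terms in the energy identity contain the factor $\hat v_r$. By (2.1),
$$
\frac12\partial_tN^2+k^2N^2\leqslant\frac{K_0}{\sqrt t}\,\|\hat v_r/r\|_{L^2(\mathbb R^2)}\,N\leqslant\frac{K_0|k|}{\sqrt t}\,N^2.
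$$
Therefore
$$
N(t,k)\leqslant e^{2K_0|k|\sqrt{t-s}-k^2(t-s)}N(s,k)\leqslant e^{2K_0^2}\,e^{-k^2(t-s)/2}N(s,k).
$$
Plancherel's theorem and dominated convergence give both claims. $\square$

*Proof of theorem 1.1.* By (3.5) and (3.6), $\|w\cdot\nabla w\|_2\leqslant Ct^{-9/8}$ for $t\geqslant T_1$. This is integrable in time. In Duhamel's formula
$$
w(t)=S(t,T_1)w(T_1)-\int_{T_1}^tS(t,s)\,\mathbb P(w\cdot\nabla w)(s)\,ds,
$$
both terms then tend to zero in $L^2$, by lemma 3.3 and dominated convergence. This is (1.7) for $p=2$. The case $p=\infty$ follows from (3.6), and the others by interpolation. Finally, (1.8) follows from (1.7) and lemma 2.1. $\square$

## 4 Flows issued from a straight filament

In this section $\bar u=\alpha u^G$. We write the proofs for $\alpha\neq0$. When $\alpha=0$, the same arguments apply with the entropy omitted.

### 4.1 The Energy class

*Proof of theorem 1.3 (i).* Fix $\varepsilon>0$ and the parameters of proposition 3.1. The aim is to bound $H(s)$ for small $s$ independently of $\varepsilon$. We use the time-independent weight $V=(1+r^2/R^2)^{-1}$. It satisfies $\mathcal AV\leqslant0$ and $r|\partial_rV|\leqslant1$, and $r\partial_rV\to0$ pointwise as $R\to+\infty$.

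We first show that $\sigma^\sharp=0$. As $|\sigma^\sharp|$ is a convex function of $\sigma$, it is a subsolution of (1.2) on $\{r>0\}$. Testing with $V$, as in the proof of proposition 2.3, gives
$$
\Big[\int V|\sigma^\sharp|\Big]_s^t\leqslant\frac1{|\alpha|}\int_s^t\!\!\int r|\partial_rV|\,|w|^2.
$$
For fixed $R$ we have $V(c+|\sigma^\sharp|)\leqslant C|w|^2$, so the term at time $s$ vanishes as $s\to0$. Letting then $R\to+\infty$, we find $\sigma^\sharp=0$.

Next apply (2.7) with the weight $V$. Its second line is now nonpositive. In its first line, we use (2.4) and $r|\partial_rg|=2y|g_\delta'|\leqslant4$. The same two limits give
$$
\int c(t)\leqslant\frac8{|\alpha|}\int_0^t\|w\|_2^2.
$$
Hence $2H(s)\leqslant(1+4|\alpha|)\sup_{]0,s]}\|w\|_2^2$. Insert this in (3.2) and let $\varepsilon\to0$. For every admissible $s<t$, we obtain
$$
\|w(t)\|_2^2\leqslant(1+4|\alpha|)\sup_{]0,s]}\|w\|_2^2.
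$$
The right-hand side tends to zero with $s$. $\square$

### 4.2 The Scale-invariant class

*Proof of theorem 1.3 (ii).* We show that $w=u-\alpha u^G$ satisfies hypothesis (i). Constants may depend on $K$ and $\alpha$.

*Step 1: decay of $w$.* A bounded solution of (1.1) satisfies Duhamel's formula up to an additive function of time alone [13, Lemma 3.1]. That function vanishes here, because $u\to0$ as $r\to+\infty$. Letting the initial time tend to zero and using $|u|\leqslant K/r$, we obtain
$$
w(t)=-\int_0^te^{(t-s)\Delta}\mathbb P\operatorname{div}(u\otimes u)(s)\,ds.
$$
The kernel of $e^{t\Delta}\mathbb P\operatorname{div}$ is bounded by $C(|x|+\sqrt t)^{-4}$. Integrating it in the vertical variable gives
$$
|w(t,x)|\leqslant C\int_0^t\!\!\int_{\mathbb R^2}\frac{dx''\,ds}{(|x'-x''|+\sqrt{t-s})^3\,(|x''|^2+s)}.
$$
Suppose that $r\geqslant\sqrt t$. The region $|x''|\geqslant r/2$ contributes at most $C\sqrt t/r^2$. Its complement contributes at most $Cr^{-3}\int_0^t\ln(2+r^2/s)\,ds\leqslant C\sqrt t/r^2$. For $r\leqslant\sqrt t$ we use the hypothesis on $u$ directly. Thus
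$$
|w(t,x)|\leqslant\frac{C\sqrt t}{r^2+t}. \tag{4.1}
$$

*Step 2: bounds on the angular momentum.* From now on $\delta=\mu=0$, so that $\sigma=1-ru_\theta/\alpha$ and $\bar\sigma=e^{-y}$. We claim that
$$
0<\sigma\leqslant1,\qquad\sigma\leqslant Ce^{-r/\sqrt t}. \tag{4.2}
$$
The function $b=\operatorname{dist}(\sigma,[0,1])^3$ is a subsolution of (1.2), and $b\leqslant|rw_\theta/\alpha|^3$. By (4.1), $m(t)=\int b/\cosh z$ is at most $Ct$. Since $b$ vanishes on the axis, integration by parts gives $m'\leqslant C(1+t^{-1/2})m$. Hence $m=0$, that is, $0\leqslant\sigma\leqslant1$. As $\sigma=1$ on the axis, the strong maximum principle gives $\sigma>0$.

For $\eta>0$, put $\xi=(r-\eta)/\sqrt t$. Then
$$
(\partial_t+u\cdot\nabla-L)e^{-\xi}=\frac{e^{-\xi}}t\Big(\frac\xi2-\sqrt t\,u_r-1-\frac{\sqrt t}r\Big)\geqslant0\qquad\text{for }\xi\geqslant\xi_0:=2K+4.
$$
In this region the coefficients are bounded, and $\sigma\to0$ uniformly as $t\to0$ by (4.1). The maximum principle for bounded solutions yields $\sigma\leqslant e^{\xi_0-\xi}$ there. Letting $\eta\to0$ proves (4.2).

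*Step 3: a localised entropy inequality.* Set $E=\frac12|w|^2+\frac{\alpha^2}{4t}c$. By (2.4), (4.1) and (4.2),
$$
\int_{\mathbb R^2}E(t,x',z)\,dx'\leqslant C\qquad\text{for all }t\text{ and }z. \tag{4.3}
$$
Since $\sigma$ is smooth with values in $]0,1]$, identity (2.8) holds classically, and $Q\geqslant0$ by lemma 2.2. Multiply it by $\alpha^2/(4t)$ and add the local energy identity of (1.5). By (2.2), the terms in $w_rw_\theta$ cancel exactly.

Let $\chi(z)=\chi_0(z/\ell)$ with $\ell\geqslant\sqrt T$, where $\chi_0\geqslant0$ is smooth, equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. The function $c$ vanishes on the axis and as $r\to+\infty$. Integrating against $\chi$, we get
$$
\frac d{dt}\int\chi E+\int\chi\Big(|\nabla w|^2+\frac{\alpha^2}{4t^2}c\Big)\leqslant\int\big(\chi''E+\chi'w_z(E+q)\big). \tag{4.4}
$$

Here $q=\sum R_iR_jF_{ij}$, where the $R_i$ are the Riesz transforms and $F=u\otimes u-\bar u\otimes\bar u$. By (4.1), $|F|\leqslant C\sqrt t\,(r+\sqrt t)^{-3}$. On each horizontal plane, $F$ is therefore bounded by $C$ in $L^1$ and by $Ct^{-1/2}$ in $L^2$.

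The part of $F$ in $\{|z|\leqslant4\ell\}$ contributes at most $C\sqrt{\ell/t}$ to the $L^2$ norm of $q$. For the remaining part we use Young's inequality in $\mathbb R^2$. The kernel of $R_iR_j$ is $O(|x|^{-3})$, so its $L^2$ norm on the plane of height $z$ is $O(z^{-2})$. This part thus contributes at most $C/\ell$ to $\|q(\cdot,z)\|_{L^2(\mathbb R^2)}$ when $|z|\leqslant2\ell$. Altogether,
$$
\|q\|_{L^2(|z|\leqslant2\ell)}\leqslant C\sqrt{\ell/t}.
$$
With (4.1) and (4.3), this bounds the right-hand side of (4.4) by $Ct^{-1/2}$, where $C$ does not depend on $\ell$.

*Step 4: the initial time.* By (4.3) and (4.4), the quantity $\int\chi(|\nabla w|^2+t^{-2}c)$ is integrable on $]0,T]$. There is thus a sequence $s_n\to0$ along which $\int\chi(s_n|\nabla w|^2+c/s_n)\to0$.

For $N\geqslant1$, (4.1) shows that $|w(s)|\leqslant CN^{-2}s^{-1/2}$ outside the disc $\{r\leqslant N\sqrt s\}$. Apply Poincaré's inequality on this disc to $(|w|-CN^{-2}s^{-1/2})_+$, and use (4.1) outside it. This gives
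$$
\int_{\mathbb R^2}|w(s)|^2\,dx'\leqslant CN^2s\int_{\mathbb R^2}|\nabla w(s)|^2\,dx'+CN^{-2}.
$$
As $N$ is arbitrary, $\int\chi E(s_n)\to0$.

Integrate (4.4) from $s_n$ to $t$, then let $n\to\infty$ and $\ell\to+\infty$. We find
$$
\frac12\|w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\leqslant C\sqrt t.
$$
Since $w$ is also bounded at positive times, it satisfies the energy equality there. Hypothesis (i) holds, and $w=0$. $\square$

## 5 Additional Results and concluding remarks

### 5.1 Flow between rotating cylinders

Consider (1.1) in the gap $R_1<r<R_2$, with periodicity in $z$ and no-slip walls rotating at angular velocities $\Omega_1,\Omega_2>0$. Axisymmetric solutions in this domain are global and smooth at positive times [14]. The Couette flow is $\bar u=(ar+b/r)e_\theta$, with $a$ and $b$ fixed by the boundary conditions.

Synge [16] proved that Rayleigh's condition $R_1^2\Omega_1<R_2^2\Omega_2$ implies linear axisymmetric stability. Joseph and Hung [12] obtained nonlinear results under further restrictions. Our method gives global axisymmetric stability at all Reynolds numbers in the quasi-Keplerian range
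$$
R_1^2\Omega_1<R_2^2\Omega_2,\qquad\Omega_2\leqslant\Omega_1, \tag{5.1}
$$
which corresponds to $a>0$ and $b\geqslant0$. Norms and integrals are now taken over one period, and $\lambda_1$ is the first Dirichlet eigenvalue of $-\Delta$ in the gap.

**Proposition 5.1.** *Suppose (5.1), and set $\kappa=1+bR_2^2/(aR_1^4)$. Every axisymmetric solution satisfies*
$$
\|u(t)-\bar u\|_2^2\leqslant\kappa\,e^{-2\lambda_1t/\kappa}\,\|u(0)-\bar u\|_2^2.
$$

The constant $\kappa$ depends only on the radii and on the ratio $\Omega_2/\Omega_1$.

*Proof.* Put $w=u-\bar u$, $\sigma=(ru_\theta-b)/a$ and $\bar\sigma=r^2$, so that $\sigma-\bar\sigma=rw_\theta/a$. Define $c$ by (2.3), now with $f(\rho)=-1/\rho$ and with $\tilde\sigma$ the projection of $\sigma$ on $[R_1^2,R_2^2]$. Identity (2.8) becomes
$$
(\partial_t+u\cdot\nabla-L)c=-\frac{2w_rw_\theta}{ar^2}-Q.
$$
With $l=\ln(\tilde\sigma/r^2)$, a direct computation gives
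$$
Q=|\nabla l|^2+\frac4r\,\partial_r\Big(l-\frac{\sigma-r^2}{r^2}\Big).
$$
The functions $l$, $\sigma-r^2$, $c$ and $\nabla c$ vanish on the walls. Hence $\int Q\geqslant0$ and $\int Lc=0$.

On the other hand, the energy identity reads
$$
\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2=2b\int\frac{w_rw_\theta}{r^2}.
$$
The functional $H=\frac12\|w\|_2^2+ab\int c$ therefore satisfies $H'+\|\nabla w\|_2^2\leqslant0$. Since $0\leqslant c\leqslant(\sigma-\bar\sigma)^2/(2R_1^4)$, we have $\|w\|_2^2\leqslant2H\leqslant\kappa\|w\|_2^2$. Poincaré's inequality concludes the proof. $\square$

### 5.2 Remaining questions

The whole argument depends on equation (1.2), in which the pressure does not appear. For flows that are not axisymmetric, the angular momentum is forced by $\partial_\theta P$, and we do not know whether theorems 1.1 and 1.3 remain true. The functional (3.1) has the scaling of the energy, so it does not decide whether the solutions of theorem 1.1 are smooth at all positive times.
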